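\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{facts}[thm]{Facts}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Rep}{{\sf Rep}}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\bfF}{\mathbf F}
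\newcommand{\sw}{\mathsf w}
\newcommand{\act}{\triangleright}

\begin{document}
\title{A normal subgroup theorem for higher rank quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a compact connected simple Lie group of rank at least two, and let $0<q<1$.
We prove that a unitary tensor functor from $\Rep(G_q)$ to a rigid C*-tensor category is fully faithful, generates a fusion category, or factors through a proper Levi subgroup.
This gives categorical analogs of the Margulis normal subgroup theorem and the Nevo--Zimmer structure theorem.
The proof studies the connected W*-algebra object which plays the role of the kernel of the functor.

As applications, the subfactor planar algebras of $G_q$ have no proper enlargements of infinite depth, and, unless $q$ is an algebraic unit, every unitary fiber functor on $\Rep(G_q)$, of any dimension, comes from a Levi subgroup whose simple factors have rank one.
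\end{abstract}

\tableofcontents

\section{Introduction}

A rigid C*-tensor category can be studied much like a discrete group.
It has unitary representations, and it can be amenable or have property (T) \cite{PV15}.
Jones and Penneys \cite{JP17} placed these properties, and their counterparts for discrete quantum groups, in the common setting of connected W*-algebra objects.

The basic property (T) categories which do not come from discrete groups are the categories $\Rep(G_q)$, where $G_q$ is the Drinfeld--Jimbo deformation of a compact simple Lie group of rank at least two \cite{Ara17,Jon16}.
They resemble lattices in higher rank Lie groups.
For such a lattice, property (T) is one half of Margulis' theorem that every non-central normal subgroup has finite index \cite{Mar91}.
The other half says that the quotient is amenable.
Here we prove that other half for $\Rep(G_q)$.

\subsection{Quotients of $\Rep(G_q)$}

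Throughout, $0<q<1$, and rigid C*-tensor categories have simple unit.
A unitary tensor functor $\bfF:\cC\to\cD$ is \emph{dominant} if every object of $\cD$ is a subobject of some $\bfF(U)$.
We think of $\cD$ as a quotient of $\cC$, whose kernel is the connected W*-algebra object $U\mapsto\cD(\bfF(U),1)$.
We call $\bfF$ \emph{spherical} if it preserves quantum dimensions.
Restriction from $G_q$ to a proper Levi subgroup is dominant but not spherical.

In rank one, quotients are abundant.
Every subfactor planar algebra contains the Temperley--Lieb--Jones planar algebra, so at index above $4$ its even half is a spherical quotient of some $\Rep(SO_q(3))$.
In higher rank, we have the following.

\begin{thmalpha}[Normal subgroup theorem]\label{thm:A}
Let $G$ be a compact connected Lie group with simple Lie algebra of rank at least two, and let $\bfF:\Rep(G_q)\to\cD$ be a dominant unitary tensor functor to a rigid C*-tensor category.
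Exactly one of the following holds.
\begin{enumerate}[(1)]
\item $\bfF$ is an equivalence.
\item $\bfF$ is spherical and $\cD$ is a fusion category.
\item $\bfF$ factors through restriction to a proper Levi subgroup $L_q\subset G_q$.
\end{enumerate}
In case (2), $q$ is an algebraic unit.
\end{thmalpha}

Case (2) does occur (Example \ref{ex:HS}), and we do not classify these finite quotients.
Case (3) can be iterated, because our argument applies to all compact connected groups.

\begin{thmalpha}\label{thm:B}
Let $G$ be a compact connected Lie group.
Every unitary tensor functor from $\Rep(G_q)$ to a rigid C*-tensor category $\cD$ factors as
$$\Rep(G_q)\longrightarrow\Rep(L_q)\xrightarrow{\ \bfF'\ }\cD$$
for a Levi subgroup $L$ with the following property.
For every simple quotient $G'$ of $L$ of rank at least two, the restriction of $\bfF'$ to $\Rep(G'_q)$ is spherical, and it is either fully faithful or generates a fusion category.
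It is fully faithful unless $q$ is an algebraic unit.
\end{thmalpha}

\subsection{Application to subfactors}

A representation $V$ of $G_q$ gives a subfactor planar algebra $\mathcal Q^V_\bullet$, whose box spaces are the endomorphism algebras of the alternating products $V\otimes\overline V\otimes V\otimes\cdots$.

\begin{thmalpha}\label{thm:C}
Let $G$ be as in Theorem \ref{thm:A}, and let $V$ be a non-trivial irreducible representation of $G_q$.
\begin{enumerate}[(1)]
\item A spherical subfactor planar algebra which properly contains $\mathcal Q^V_\bullet$ has finite depth.
There is none unless $q$ is an algebraic unit.
\item Suppose $q$ is not an algebraic unit.
A unitary tensor functor $\bfF$ from $\Rep(G_q)$ to the bimodules over a factor is fully faithful as soon as $\bfF(V)$ is irreducible.
\end{enumerate}
\end{thmalpha}

\subsection{Application to compact quantum groups}

Unitary fiber functors on $\Rep(G_q)$ produce the compact quantum groups monoidally equivalent to $G_q$, and the ergodic actions of $G_q$ of full quantum multiplicity.
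Bichon, De Rijdt and Vaes classified them for $SU_q(2)$, where they give the free orthogonal quantum groups \cite{BDV06}.
In higher rank, Neshveyev and Yamashita showed that the fiber functors with the \emph{classical} dimension function factor through the maximal torus \cite{NY16}.
We need no hypothesis on dimensions.

\begin{thmalpha}\label{thm:D}
Let $G$ be a compact connected Lie group.
\begin{enumerate}[(1)]
\item If $q$ is not an algebraic unit, every unitary fiber functor on $\Rep(G_q)$ factors through a Levi subgroup whose simple factors all have rank one.
\item For every $q$, a compact quantum group which is monoidally equivalent to $SU_q(3)$ and not of Kac type is given by a fiber functor which factors through $U_q(2)$.
\end{enumerate}
\end{thmalpha}

Fiber functors for quantum $GL(2)$ are described by explicit matrix data in \cite{Mro14}.

\subsection{Earlier work and the method}

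The closest earlier result is the one in \cite{NY16}.
It rests on the computation of the Poisson boundary of $\Rep(G_q)$ \cite{Tom07} and on its universal property \cite{NY17}, which concerns functors with the amenable dimension function.
That argument does not see the rank.

Our strategy comes from ergodic theory.
Contracting along a wall of the Weyl chamber (Section \ref{sec:contraction}) is the idea of Margulis' factor theorem \cite{Mar91}.
Combining it with a Gauss map (Section \ref{sec:gauss}) is due to Nevo and Zimmer \cite{NZ02}, and was carried out for Lie group actions on von Neumann algebras by Boutonnet and Houdayer \cite{BH21}.
Lemma \ref{lem:furstenberg} is modeled on Furstenberg's proof of Borel density \cite{Fur76}.
We have no ambient Lie group, no points, and no stabilizers, so each of these steps needs a replacement.
Figure \ref{fig:dictionary} lists them.

\begin{figure}[!ht]
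\centering
\begin{tabular}{|l|l|}
\hline
Lattices and Lie groups & $\Rep(G_q)$\\\hline
Normal subgroup & Commutative connected algebra object $A$\\
Measure invariant under a Borel subgroup & Invariant state $\psi$ on $A$\\
Singular element of a split torus & Extremal matrix coefficient of $V_{\lambda_i}$\\
Lebesgue density theorem & Spectral projection $P$ of positive Haar measure\\
Stabilizer Lie algebra & Subobject on which the braiding is natural\\\hline
\end{tabular}
\caption{Dictionary for the proof}
\label{fig:dictionary}
\end{figure}

\section{Background}

\begin{nota}
Let $G$ be a compact connected Lie group with maximal torus $T$, simple roots $(\alpha_i)_{i\in I}$, Weyl vector $\rho$, and longest Weyl group element $w_0$.
Fix a Weyl invariant inner product on the weights with $(\alpha_i,\alpha_i)\in2\mathbb Z$.
The \emph{Levi subgroups} are the subgroups $L_J\supseteq T$ with simple roots $J\subseteq I$.
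Levi subgroups and quotients of $G$ are deformed using the restricted inner product.

We write $\cC=\Rep(G_q)$, and $(\cO,\Delta,S,\varepsilon)$ for the Hopf $*$-algebra of matrix coefficients, with Haar state $h$.
Each $U\in\cC$ acts on a Hilbert space $H_U$ with an orthonormal basis $(e_a)$ of weight vectors.
Its matrix coefficients are $u_{\zeta\xi}=(\langle\,\cdot\,\xi,\zeta\rangle\otimes\id)(U)$ and $u_{ab}=u_{e_ae_b}$.
For the irreducible $V_\lambda$ of highest weight $\lambda$, the highest and lowest basis vectors are $e_+$ and $e_-$.
\end{nota}

\subsection{The quantum groups $G_q$}

We follow the conventions of \cite[\S2.4]{NT13}.
In particular, the generators $E_i,K_i$ of the quantized enveloping algebra are functionals on $\cO$ with $E_i(xy)=E_i(x)\varepsilon(y)+K_i(x)E_i(y)$.
Each $i\in I$ gives a copy of $SU_{q_i}(2)$, with $q_i=q^{(\alpha_i,\alpha_i)/2}$, acting on every $H_U$.

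\begin{facts}\label{facts}
The following are standard \cite{NT13,KS98}.
\begin{enumerate}[(1)]
\item $G_q$ is coamenable, so $\cO$ has a single quantum group completion $C(G_q)$, on which $h$ is faithful.
\item The coefficients $u_{a+}$ of the $V_\lambda$ generate $\cO$ as a $*$-algebra.
\item $\cC$ has two braidings $c^\pm$, with $c^-_{U,V}=(c^+_{V,U})^{-1}$ and $(c^\pm_{U,V})^*=c^\pm_{V,U}$.
For weight vectors,
$$c^\pm(\xi\otimes\zeta)=q^{\pm(\wt\xi,\wt\zeta)}\,\zeta\otimes\xi+\sum\zeta'\otimes\xi',$$
where $\wt\zeta'>\wt\zeta$ and $\wt\xi'<\wt\xi$ for $c^+$, and the opposite inequalities hold for $c^-$.
\item (Soibelman) Let $\pi_i$ be the representation of $\cO$ on $\ell^2(\mathbb Z_{\ge0})$ obtained from the standard representation of $C(SU_{q_i}(2))$.
The counit factors through $\pi_i(C(G_q))$.
The irreducible representations of $C(G_q)$ are the products $\pi_{i_1}\otimes\cdots\otimes\pi_{i_n}\otimes t$, where $s_{i_1}\cdots s_{i_n}$ is a reduced word and $t\in T$.
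\item (Quantum Weyl element) Let $\sw_i$ be the vacuum vector state of $\pi_i$.
In the spin $l$ representation of $SU_{q_i}(2)$, it sends the basis vector of weight $m$ to the basis vector of weight $-m$, times a scalar of modulus $q_i^{(l-m)(l+m+1)}$.
\end{enumerate}
\end{facts}

The fact that $c^-_{V_\lambda,U}$ is an intertwiner gives, for coefficients $u_{a+}$ of $V_\lambda$ and weight vectors $\zeta,\xi\in H_U$,
\begin{equation}\label{eq:RTT}
u_{a+}u_{\zeta\xi}\in q^{(\wt e_a,\wt\zeta)-(\lambda,\wt\xi)}u_{\zeta\xi}u_{a+}+\sum_{\wt e_b<\wt e_a}\cO\,u_{b+}.
\end{equation}
Let $\sw$ be the convolution of the states $\sw_i$ along a reduced word for $w_0$.
By (5), applied to the extremal weight vectors along this word for the first claim,
\begin{equation}\label{eq:weyl}
|\sw(u_{-+})|=1\text{ for every }V_\lambda,
\qquad
\sw_U:=(\id\otimes\sw)(U)\text{ is invertible for every }U.
\end{equation}

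\begin{lem}\label{lem:levi}
Every closed quantum subgroup $K\subseteq G_q$ containing $T$ is a Levi subgroup.
\end{lem}
\begin{proof}
This is well known.
Let $J$ be the set of $i$ such that $\pi_i$ factors through $C(K)$.
If $\pi_{i_1}\otimes\cdots\otimes\pi_{i_n}\otimes t$ factors through $C(K)$, then so does each $\pi_{i_k}$: tensor with $t^{-1}$ and apply the counit to the other factors.
The converse is clear.
So $C(K)$ and $C(L_{J,q})$ are quotients of $C(G_q)$ with the same irreducible representations.
\end{proof}

\begin{defn}
Let $I'\subseteq I$ be a connected component of the Dynkin diagram.
A representation is \emph{$I'$-trivial} if $SU_{q_k}(2)$ acts trivially for all $k\in I'$.
For $i\in I'$, we fix a positive multiple $\lambda_i$ of the $i$-th fundamental weight which lies in the root lattice.
\end{defn}

The weight $\lambda_i$ is a combination of all the $\alpha_k$, $k\in I'$, with strictly positive coefficients.
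So $V_\mu$ is $I'$-trivial if $(\mu,\lambda_i)=0$.
It is also $I'$-trivial if it has a non-zero vector fixed by all $SU_{q_k}(2)$, $k\in I'$.

\subsection{The algebra of a tensor functor}

Let $\bfF:\cC\to\cD$ be a unitary tensor functor to a C*-tensor category, whose unit for the moment need not be simple.
We write $\cD(U,W)$ for $\cD(\bfF(U),\bfF(W))$.
Viewing $\cD$ as a $\cC$-module category with basepoint $1$ gives a C*-algebra object in the sense of \cite{JP17}.
We use its concrete model, due to Neshveyev and Yamashita.

A \emph{Yetter--Drinfeld (YD) module} has a coaction $\delta(a)=a_{(1)}\otimes a_{(2)}\in\cO\otimes A$ and a left $\cO$-action $\act$ such that
\begin{equation}\label{eq:YD}
\delta(x\act a)=x_{(1)}a_{(1)}S(x_{(3)})\otimes x_{(2)}\act a_{(2)}.
\end{equation}
A \emph{commutative YD algebra} is a unital $*$-algebra and a YD module such that $\delta$ is a unital $*$-homomorphism, each map $a\mapsto(u_{kl}\act a)_{k,l}\in B(H_U)\otimes A$ is a unital $*$-homomorphism, and
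\begin{equation}\label{eq:comm}
ab=b_{(2)}\,\bigl(S^{-1}(b_{(1)})\act a\bigr).
\end{equation}

\begin{thm}[{\cite[Thm.~2.1]{NY14}}]\label{thm:duality}
There is a commutative YD algebra $A$ such that
$$\cD(U,W)=\{t\in B(H_U,H_W)\otimes A:\ (\id\otimes\delta)(t)=W_{12}t_{13}U_{12}^*\}.$$
Composition and adjoints are those of matrices, $\cC(U,W)$ consists of the scalar matrices in this space, and
$$t\otimes\id_Z=t_{13},\qquad \id_Z\otimes t=(z_{kl}\act t)_{k,l},$$
where the coefficients $z_{kl}$ of $Z$ act entrywise.
Unital YD $*$-homomorphisms between such algebras correspond to unitary tensor functors under $\cC$ between the subcategories generated by $\cC$.
\end{thm}

If $\cD$ has simple unit, the isotypic components of $A$ are finite dimensional, the trivial one is $\C$, and $\varphi=(h\otimes\id)\delta$ is a faithful state.
Moreover, $\bfF$ is fully faithful exactly when $A=\C$.

We grade a comodule by weights using $T$, so that if $\delta(y_a)=\sum_bu_{ab}\otimes y_b$, then $y_a$ has weight $\wt e_a$.
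By \eqref{eq:YD}, acting by $u_{\zeta\xi}$ shifts weights by $\wt\zeta-\wt\xi$.

\begin{ex}\label{ex:levi}
Restriction to $L_q$ corresponds to $\cO(G_q/L_q)\subset\cO$, with $\delta=\Delta$ and $x\act f=x_{(1)}fS(x_{(2)})$.
Suppose $L=L_J$ and $i\notin J$.
The projection onto $\C e_+\subset V_{\lambda_i}$ is an $L_q$-morphism.
Its left and right traces, formed with the standard duality maps of $\cC$, are $q^{\pm(2\rho,\lambda_i)}$.
These differ, so a functor which factors through a proper Levi subgroup is not spherical.
\end{ex}

\subsection{Invariant states}

\begin{defn}
A state $\psi$ on $A$ is \emph{invariant} if it vanishes on elements of non-zero weight and $\psi(x\act a)=\varepsilon(x)\psi(a)$ for all $x\in\cO$ and $a\in A$.
We do not require invariance under $\delta$.
\end{defn}

\begin{lem}\label{lem:states}
Invariant states exist.
Let $\psi$ be one, with GNS space $\cH$ and cyclic vector $\Omega$.
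\begin{enumerate}[(1)]
\item $\cH=\bigoplus_\mu\cH_\mu$ is graded by weights, and $\pi(x)a\Omega=(x\act a)\Omega$ defines a $*$-representation of $\cO$.
\item $\psi(ab)=\psi(\theta(b)a)$, where $\theta(b)=S^{-2}(b_{(1)})\act b_{(2)}$.
\item If $a\Omega=0$, then $a$ acts as zero on $\cH$.
\end{enumerate}
\end{lem}
\begin{proof}
The algebra $A$ is spanned by entries of morphisms in a C*-category, so it has a universal C*-norm.
The dual of $G_q$ is amenable \cite{Tom06}.
Thus there is a net $x_n\in\cO\subset\ell^1(\widehat{G_q})$ of states with $\|x_nx-\varepsilon(x)x_n\|_1\to0$ for all $x\in\cO$.
We have $\|x\act a\|\le\|x\|_1\|a\|$.
So for any state $\omega$, a cluster point of the states $\omega(x_n\act\,\cdot\,)$, averaged over $T$, is invariant.

Applying invariance to $x_{(2)}\act\bigl((S^{-1}(x_{(1)})\act b)a\bigr)$ gives
$$\psi(b(x\act a))=\psi((S^{-1}(x)\act b)a).$$
Since $S^{-1}(x)\act b^*=(x^*\act b)^*$, this proves (1).
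Combined with \eqref{eq:comm}, it proves (2).
If $a\Omega=0$, then $\psi(b'ab)=\psi(\theta(b)b'a)=0$ for all $b,b'$, which is (3).
\end{proof}

We write $\Tr^\ell,\Tr^r:\cD(U,U)\to\cD(1,1)\subset A$ for the left and right traces formed with the standard duality maps of $\cC$.

\begin{lem}\label{lem:traces}
Suppose $\psi$ is invariant and $(\id\otimes\psi)\delta=\psi(\,\cdot\,)1$.
Then $\id\otimes\psi:\cD(U,W)\to\cC(U,W)$ is a conditional expectation which commutes with tensoring by identities on either side, and $\psi\circ\Tr^\ell=\psi\circ\Tr^r$.
If $\cD$ has simple unit, then $\bfF$ is spherical.
\end{lem}
\begin{proof}
The first claim follows from the formulas in Theorem \ref{thm:duality}.
Hence $\psi(\Tr^\ell t)$ and $\psi(\Tr^rt)$ both equal the trace of $(\id\otimes\psi)(t)$ in $\cC$.
If the unit is simple, this says that the duality maps of $\cC$ are balanced in $\cD$.
\end{proof}

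\section{Contraction along a wall}\label{sec:contraction}

In this section we fix $A$ and an invariant state $\psi$, with $(\cH,\pi,\Omega)$ as in Lemma \ref{lem:states}.
The aim is to push elements of an induced module into its part fixed by a singular direction, without losing too much information.

\subsection{Fixed vectors and an absorbing projection}

For a dominant weight $\lambda$, consider the coefficients $s=u_{++}$ and $z=u_{-+}$ of $V_\lambda$.

\begin{lem}\label{lem:fixed}
The space $\ker(1-\pi(s))$ is $\pi(\cO)$-invariant.
On it, $\pi(u_{a+})=0$ for $a\ne+$, and $\pi(u_{\zeta\xi})=0$ unless $(\lambda,\wt\zeta-\wt\xi)=0$.
Consequently
$$\cH^\lambda:=\ker(1-\pi(s))\cap\bigoplus_{(\lambda,\mu)=0}\cH_\mu$$
is $\pi(\cO)$-invariant.
\end{lem}
\begin{proof}
Let $\cK$ be the joint kernel of the $\pi(u_{a+})$ with $a\ne+$.
It contains $\ker(1-\pi(s))$, because $\sum_au_{a+}^*u_{a+}=1$.
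It is invariant by \eqref{eq:RTT}, so the adjoints of these operators also vanish on it.
Unitarity of $V_\lambda$ and of its conjugate now shows that $\pi(s)$ and $\pi(s)^*$ are isometric on $\cK$.
By \eqref{eq:RTT} with $a=+$, on $\cK$ we have
$$\pi(s)\pi(u_{\zeta\xi})\pi(s)^*=q^{(\lambda,\wt\zeta-\wt\xi)}\pi(u_{\zeta\xi}).$$
Taking norms, $\pi(u_{\zeta\xi})$ vanishes on $\cK$ unless the exponent is zero.
So $\pi(s)$ is central on $\cK$, and the claims follow.
\end{proof}

From now on $\lambda$ is one of the $\lambda_i$.
By \eqref{eq:RTT} with $a=-$,
\begin{equation}\label{eq:normal}
zu_{\zeta\xi}=q^{(w_0\lambda,\wt\zeta)-(\lambda,\wt\xi)}u_{\zeta\xi}z.
\end{equation}
Taking adjoints, $z^*$ satisfies the same relation, and $z$ is normal.
Put $r=z^*z$, and define a normal unital completely positive map on $L^\infty(G_q)$ by
$$\Phi_0(f)=\sum_au_{-a}fu_{-a}^*,$$
where $u_{-a}$ runs over the lowest row of $V_\lambda$.

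\begin{lem}\label{lem:absorb}
The spectral projection $P=1_{\{1\}}(r)$ lies in $C(G_q)$, and $\sw(P)=1$.
We have $Pu_{-a}=0$ for $a\ne+$, and $\Phi_0^n(1-P)\to0$ weakly.
\end{lem}
\begin{proof}
The element $z^n$ is the coefficient $u_{-+}$ of $V_{n\lambda}$.
The orthogonality relations and the Weyl formula for quantum dimensions give, for $n\ge0$,
$$h(r^n)=\frac{q^{-n(2\rho,\lambda)}}{d(V_{n\lambda})}=\prod_{\alpha>0}\frac{1-q^{2(\rho,\alpha)}}{1-q^{2(\rho,\alpha)}q^{2n(\lambda,\alpha)}}.$$
Expanding the geometric series, these are the moments of a probability measure on $\{1,q^2,q^4,\dots\}$.
So $r$ is injective on $L^2(G_q)$, and $1$ is isolated in its spectrum.
Thus $P\in C(G_q)$, and $\sw(P)=1$ by \eqref{eq:weyl}.
Since $\sum_{a\ne+}u_{-a}u_{-a}^*=1-r$, we get $Pu_{-a}=0$ for $a\ne+$.

By \eqref{eq:normal}, $u_{-a}r=q^{-2k_a}ru_{-a}$, where $k_a=(\lambda,\lambda-\wt e_a)$ is a positive integer for $a\ne+$.
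In particular $u_{-a}u_{-a}^*$ commutes with $r$.
For $\epsilon>0$,
$$\Phi_0(r^\epsilon)=r^\epsilon\sum_aq^{-2\epsilon k_a}u_{-a}u_{-a}^*\ \ge\ r^\epsilon+(q^{-2\epsilon}-1)\,r^\epsilon(1-r).$$
So the bounded sequence $\Phi_0^n(r^\epsilon)$ increases, and $\Phi_0^n(r^\epsilon(1-r))\to0$ weakly.
Now
$$1-P\le(1-r^\epsilon)+(1-q^2)^{-1}r^\epsilon(1-r).$$
Hence $\limsup_n\omega(\Phi_0^n(1-P))\le\omega(1-r^\epsilon)$ for every normal state $\omega$.
The right side tends to $0$ with $\epsilon$, since $r$ is injective.
\end{proof}

\subsection{The contraction}

The space $\cO\otimes\cH$ is a YD module, with coaction $\Delta\otimes\id$ and action
$$x\act(f\otimes m)=x_{(1)}fS(x_{(3)})\otimes\pi(x_{(2)})m.$$

\begin{defn}
A \emph{closed induced submodule} is a YD submodule $\cE\subseteq\cO\otimes\cH$ whose isotypic components are closed, and which lies in the span of the $u_{\zeta\xi}\otimes m$ with $m\in\cH_{\wt\xi}$.
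We put $\cE^\lambda=\cE\cap(\cO\otimes\cH^\lambda)$.
This is a YD submodule by Lemma \ref{lem:fixed}.
\end{defn}

\begin{ex}\label{ex:iota}
By \eqref{eq:YD}, $\iota(a)=a_{(1)}\otimes a_{(2)}\Omega$ is a YD map.
If $\cD$ has simple unit, then $\iota(A)$ is a closed induced submodule.
\end{ex}

We regard elements of $\cO\otimes\cH$ as operators $L^2(G_q)\to L^2(G_q)\otimes\cH$, and write $L^\infty(G_q)\bar\otimes\cH$ for the weak closure.
An element of this closure is determined by its isotypic components, which lie in $\cO\otimes\cH$.
Let $Q$ be the projection onto $\cH^\lambda$.

\begin{prop}\label{prop:contraction}
Let $\cE$ be a closed induced submodule and $\eta\in\cE$.
There is an $\eta_\infty\in L^\infty(G_q)\bar\otimes\cH$, all of whose isotypic components lie in $\cE^\lambda$, such that
$$(P\otimes1)\eta_\infty P=(P\otimes Q)\eta P.$$
\end{prop}
\begin{proof}
By \eqref{eq:normal}, $Pu_{\zeta\xi}P=0$ unless $(w_0\lambda,\wt\zeta)=(\lambda,\wt\xi)$, and in that case $z$ commutes with $u_{\zeta\xi}$.
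We may assume that $\eta$ has a weight $\nu$, so it is a sum of terms $u_{\zeta\xi}\otimes m$ with $\wt\zeta=\nu$ and $m\in\cH_{\wt\xi}$.
If $(w_0\lambda,\nu)\ne0$, then $(P\otimes Q)\eta P=0$ and we take $\eta_\infty=0$.
So assume $(w_0\lambda,\nu)=0$.
Then only vectors $m$ of weight orthogonal to $\lambda$ contribute to $(P\otimes1)\eta P$.

The coefficient $u_{--}$ of $V_\lambda$ acts on $\cO\otimes\cH$ by
$$\Phi(\eta)=\sum_bB_b\,\eta\,u_{-b}^*,\qquad B_b=\sum_au_{-a}\otimes\pi(u_{ab}).$$
Unitarity of $V_\lambda$ gives
\begin{equation}\label{eq:rows}
\sum_bB_b(f\otimes1)B_b^*=\Phi_0(f)\otimes1.
\end{equation}
So $\Phi$ extends to a normal contraction of $L^\infty(G_q)\bar\otimes\cH$.
Let $\eta_\infty$ be a weak cluster point of $\frac1n\sum_{k<n}\Phi^k(\eta)$.
It is fixed by $\Phi$, and its isotypic components lie in $\cE$.

By Lemma \ref{lem:absorb}, $(P\otimes1)\Phi(\eta)P=(z\otimes\pi(s))(P\otimes1)\eta Pz^*$.
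Conjugation by $z$ is trivial on $P\cO P$, so
$$(P\otimes1)\Phi^k(\eta)P=(P\otimes\pi(s)^k)\eta P.$$
The contraction $\pi(s)$ preserves weights, so the mean ergodic theorem gives the stated formula.

It remains to show that $\eta'=(1\otimes(1-Q))\eta_\infty$ vanishes.
It is fixed by $\Phi$, since $Q$ commutes with $\pi(\cO)$, and $(P\otimes1)\eta'P=0$.
Thus
$$\eta'=\Phi^n\bigl(((1-P)\otimes1)\eta'\bigr)+\Phi^n\bigl((P\otimes1)\eta'(1-P)\bigr).$$
By Cauchy--Schwarz and \eqref{eq:rows}, for unit vectors $v,v'$,
$$|\langle\eta'v,v'\rangle|\le\|\eta'\|\Bigl(\langle(\Phi_0^n(1-P)\otimes1)v',v'\rangle^{1/2}+\langle\Phi_0^n(1-P)v,v\rangle^{1/2}\Bigr).$$
This tends to $0$ by Lemma \ref{lem:absorb}.
\end{proof}

For $m\in\cH$, write $\eta^m=(\id\otimes\langle\,\cdot\,,m\rangle)(\eta)$ and $\cE[m]=\{\eta^m:\eta\in\cE\}$.
This is a subcomodule of $\cO$, so it is a sum of spaces $\{u_{\zeta\xi}:\zeta\in H_U\}$ with $U$ irreducible and $0\ne\xi\in H_U$.
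Part (2) below is where higher rank enters.

\begin{cor}\label{cor:detect}
Let $\cE$ be a closed induced submodule.
\begin{enumerate}[(1)]
\item If $\cE^\lambda\subseteq\C(1\otimes\Omega)$, then $\cE[m]=0$ for every $m\in\cH^\lambda$ orthogonal to $\Omega$.
\item Let $I'$ be a component with $|I'|\ge2$.
If $\cE^{\lambda_i}$ is $I'$-trivial for all $i\in I'$, then $\cE[\Omega]$ is $I'$-trivial.
\end{enumerate}
\end{cor}
\begin{proof}
For $m\in\cH^\lambda$, Proposition \ref{prop:contraction} gives $P\eta^mP=P\eta_\infty^mP$.
Also $\sw(Pu_{\zeta\xi}P)=\langle\sw_U\xi,\zeta\rangle$.

In (1) we have $\eta_\infty^m=0$.
So if $u_{\zeta\xi}\in\cE[m]$ for all $\zeta$, then $\sw_U\xi=0$, and $\xi=0$ by \eqref{eq:weyl}.

For (2), suppose $U$ is irreducible, $\xi\ne0$, and $u_{\zeta\xi}\in\cE[\Omega]$ for all $\zeta$.
Let $k\in I'$.
Since $|I'|\ge2$, we can choose $\lambda=\lambda_i$ with $i\in I'$ and $(w_0\lambda,\alpha_k)=0$.
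Let $\mathbb E_k$ be the $h$-preserving conditional expectation on $L^\infty(G_q)$ which averages over left translations by $SU_{q_k}(2)$.
Thus $\mathbb E_k(u_{\zeta\xi})=u_{p_k\zeta,\xi}$, where $p_k$ is the projection onto the $SU_{q_k}(2)$-fixed vectors.

The vector $e_-\in V_\lambda$ is fixed by $SU_{q_k}(2)$, so $z$ and $P$ lie in the range of $\mathbb E_k$.
By hypothesis, so does every $\eta_\infty^\Omega$.
Therefore $P\,\mathbb E_k(u_{\zeta\xi})P=Pu_{\zeta\xi}P$.
Applying $\sw$ gives $p_k\sw_U\xi=\sw_U\xi$.
This holds for all $k\in I'$, and $\sw_U\xi\ne0$, so $U$ is $I'$-trivial.
\end{proof}

\section{The Gauss map}\label{sec:gauss}

We now show that the part of $A$ fixed by a singular direction is small, unless $\bfF$ comes from a Levi subgroup.

\begin{assumption}\label{ass}
In this section, $\cD$ is a rigid C*-tensor category, $\bfF$ does not factor through a proper Levi subgroup, and $\psi$ is an extreme point of the compact convex set of invariant states.
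\end{assumption}

\begin{lem}\label{lem:scalar}
If $a\in A$ and $\iota(a)\in\cO\otimes\Omega$, then $a\in\C$.
\end{lem}
\begin{proof}
Let $A_1$ be the set of such $a$.
By Lemma \ref{lem:states}(3), $a\in A_1$ exactly when the second leg of $\delta(a)$ acts on $\cH$ by scalars.
So $A_1$ is a YD $*$-subalgebra, and $\Theta=(\id\otimes\psi)\delta:A_1\to\cO(G_q/T)$ is a YD $*$-homomorphism.
It is injective, since $h\circ\Theta=\varphi$.

Its image corresponds to a tensor category between $\Rep(G_q)$ and $\Rep(T)$.
By Tannaka--Krein duality and Lemma \ref{lem:levi}, the image is $\cO(G_q/L_q)$ for a Levi subgroup $L$.
Applying Theorem \ref{thm:duality} to $\Theta^{-1}$, we see that $\bfF$ factors through $\Rep(L_q)$.
So $L=G$ and $A_1=\C$.
\end{proof}

Below, a morphism in $\cD(U,W)$ also denotes the operator $H_U\otimes\cH\to H_W\otimes\cH$ it defines.
The braidings of $\cC$ are morphisms in $\cD$, but they need not be natural for morphisms of $\cD$.

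\begin{lem}\label{lem:furstenberg}
Let $V\in\cC$ be irreducible, let $c\in\{c^+,c^-\}$, and let $p\in\cD(V,V)$ be a projection.
Suppose that for every $W\in\cC$, $c_{W,V}^{-1}$ maps the range of $p\otimes\id_W$ into the range of $\id_W\otimes p$.
Then $p=0$ or $p=\id_V$.
\end{lem}
\begin{proof}
Let $W$ be irreducible.
Let $w\in H_W$ be its lowest basis vector if $c=c^+$, and its highest if $c=c^-$.
By Facts \ref{facts}(3), $c_{W,V}^{-1}(\zeta\otimes w)=w\otimes\kappa\zeta$, where $\kappa\zeta=q^{\mp(\wt w,\wt\zeta)}\zeta$.
Let $\cK\subseteq H_V\otimes\cH$ be the range of $p$.
By hypothesis, $w\otimes\kappa\cK$ lies in the range of $\id_W\otimes p$.
Compressing to $w\otimes H_V\otimes\cH$ gives
\begin{equation}\label{eq:dominate}
u_{ww}\act p\ \ge\ \text{the projection onto }\kappa\cK.
\end{equation}
Since $\psi$ is invariant, $u_{ww}\act p$ and $p$ have the same expectation at each vector $\zeta\otimes\Omega$.
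So if $\kappa\zeta=\tau\zeta$, then
\begin{equation}\label{eq:distance}
\|(1-p)(\zeta\otimes\Omega)\|\le\dist(\zeta\otimes\Omega,\kappa\cK)\le\|\tau^{-1}\kappa(1-p)(\zeta\otimes\Omega)\|.
\end{equation}
The second inequality uses the vector $\tau^{-1}\kappa p(\zeta\otimes\Omega)\in\kappa\cK$.

\medskip\noindent\textbf{Claim 1:} The operator $p$ commutes with $\kappa$.

We use downward induction on the eigenvalue $\tau$.
Suppose $p$ commutes with the eigenprojections for all larger eigenvalues.
Then $(1-p)(\zeta\otimes\Omega)$ lies in the sum of the eigenspaces with eigenvalue at most $\tau$.
By \eqref{eq:distance}, it lies in the $\tau$-eigenspace.
So the entries of $p$ leading out of this eigenspace kill $\Omega$, and they act as zero by Lemma \ref{lem:states}(3).
As $p$ is self-adjoint, it commutes with the $\tau$-eigenprojection.

\medskip\noindent\textbf{Claim 2:} For each entry $a$ of $p$, the vector $a\Omega$ has weight zero, and $\pi(x)a\Omega=\varepsilon(x)a\Omega$ for all $x\in\cO$.

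As $W$ varies, the operators $\kappa$ separate weights, so the first assertion follows from Claim 1.
Also $\kappa\cK=\cK$, so the operator $u_{ww}\act p-p$ is positive by \eqref{eq:dominate}.
It has expectation zero at every $\zeta\otimes\Omega$, so it kills these vectors.
Thus $a\Omega$ is fixed by the contraction $\pi(u_{ww})$, and hence by its adjoint.
For either choice of $c$, it follows that $a\Omega$ is fixed by the coefficient $u_{++}$ of every $V_\lambda$.
By Lemma \ref{lem:fixed} and Facts \ref{facts}(2), $\pi=\varepsilon$ on the space of such vectors.

\medskip
Now let $a=(\langle\,\cdot\,\zeta,\zeta\rangle\otimes\id)(p)$ for a unit vector $\zeta$, so that $0\le a\le1$.
By \eqref{eq:comm} and Claim 2, $ab\Omega=ba\Omega$ for all $b\in A$.
By Lemma \ref{lem:states}(3), $a$ commutes with $A$ on $\cH$.
So $b\mapsto\langle b\Omega,a\Omega\rangle$ is a positive functional dominated by $\psi$, and it is invariant by Claim 2.
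Since $\psi$ is extreme, $a\Omega\in\C\Omega$.

By polarization, the same holds for all entries of $p$.
These entries span a subcomodule of $A$, so they are scalars by Lemma \ref{lem:scalar}.
Hence $p\in\cC(V,V)=\C$.
\end{proof}

\begin{prop}\label{prop:gauss}
Let $I'$ be a component, $i\in I'$, and $\lambda=\lambda_i$.
Then $\iota(A)^\lambda$ is $I'$-trivial.
\end{prop}
\begin{proof}
Let $M=\iota^{-1}(\cO\otimes\cH^\lambda)$.
This is a YD submodule of $A$, and applying $\varepsilon\otimes\id$ shows that $M\Omega\subseteq\cH^\lambda$.
Let $M(Y)$ be the space of $y\in\cD(1,Y)$ with entries in $M$.
Fix an irreducible $V\in\cC$ and $c\in\{c^+,c^-\}$.
For $y\in M(Y)$, put
$$t_y=\id_V\otimes y-c_{Y,V}(y\otimes\id_V)\in\cD(V,V\otimes Y).$$
Let $p\in\cD(V,V)$ be the projection onto the joint kernel of all the $t_y$, for all $Y$.
Finitely many $t_y$ suffice to define $p$, since $\cD(V,V)$ is finite dimensional.

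\medskip\noindent\textbf{Claim 1:} $p=0$ or $p=\id_V$.

Let $R:1\to\overline W\otimes W$ and $\overline R:1\to W\otimes\overline W$ be duality maps in $\cC$.
Put $Y'=\overline W\otimes Y\otimes W$ and $y'=(\id_{\overline W}\otimes y\otimes\id_W)R$.
Then $y'\in M(Y')$, because $M$ is stable under $\act$.
Also $y\otimes\id_W=(\overline R^*\otimes\id)(\id_W\otimes y')$.
Using $t_{y'}p=0$ and naturality of $c$ for $\overline R^*$, we get
\begin{align*}
(\id_V\otimes y\otimes\id_W)\,c_{W,V}(\id_W\otimes p)
&=(\id_V\otimes\overline R^*\otimes\id)(c_{W,V}\otimes\id_{Y'})\bigl(\id_W\otimes(\id_V\otimes y')p\bigr)\\
&=(\id_V\otimes\overline R^*\otimes\id)\,c_{W\otimes Y',V}(\id_W\otimes y'\otimes p)\\
&=c_{Y\otimes W,V}(y\otimes\id_W\otimes p)\\
&=\bigl(c_{Y,V}(y\otimes\id_V)\otimes\id_W\bigr)\,c_{W,V}(\id_W\otimes p).
\end{align*}
That is, $(t_y\otimes\id_W)c_{W,V}(\id_W\otimes p)=0$.
So the isomorphism $c_{W,V}$ maps the range of $\id_W\otimes p$ into the range of $p\otimes\id_W$.
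These objects of $\cD$ have the same quantum dimension, so the map is onto.
Lemma \ref{lem:furstenberg} now proves the claim.

\medskip\noindent\textbf{Claim 2:} $p\ne0$ when $(V,c)=(V_\lambda,c^+)$, and when $(V,c)=(\overline{V_\lambda},c^-)$.

Let $v$ be the highest basis vector of $V_\lambda$ in the first case, and the lowest basis vector of $\overline{V_\lambda}$ in the second.
The coefficient $u_{vv}$ is $s$ or $s^*$, so it fixes $\cH^\lambda$ pointwise.
By unitarity, the other coefficients in its column vanish on $\cH^\lambda$.
Writing $y=\sum_be_b\otimes y_b$, we get
\begin{align*}
(\id_V\otimes y)(v\otimes\Omega)&=\sum_bv\otimes e_b\otimes y_b\Omega,\\
c_{Y,V}(y\otimes\id_V)(v\otimes\Omega)&=\sum_bq^{(\lambda,\wt e_b)}\,v\otimes e_b\otimes y_b\Omega.
\end{align*}
The vector $y_b\Omega\in\cH^\lambda$ has weight $\wt e_b$, so it vanishes unless the exponent is zero.
Thus every $t_y$ kills $v\otimes\Omega$, and $p\ne0$.

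\medskip
In both cases of Claim 2, all the $t_y$ therefore vanish.
For fixed $c$, the class of $V\in\cC$ for which all the $t_y$ vanish is closed under tensor products and subobjects.
Since $V_\lambda$ is contained in a tensor power of $\overline{V_\lambda}$, we conclude that
$$c^+_{Y,V_\lambda}(y\otimes\id)=\id\otimes y=c^-_{Y,V_\lambda}(y\otimes\id)\qquad\text{for all }y\in M(Y).$$
If $Y=V_\mu$ and $y\ne0$, the entries of $y$ are linearly independent, so $c^+_{Y,V_\lambda}=c^-_{Y,V_\lambda}$.
On the product of the highest weight vectors this reads $q^{(\mu,\lambda)}=q^{-(\mu,\lambda)}$.
Hence $(\mu,\lambda)=0$, and $Y$ is $I'$-trivial.
\end{proof}

\section{The normal subgroup theorem}

We now combine the previous two sections, first for $A$ itself and then for a larger algebra.

\subsection{Functors which do not come from a Levi subgroup}

\begin{thm}\label{thm:NZ}
Let $\bfF:\Rep(G_q)\to\cD$ be a unitary tensor functor to a rigid C*-tensor category which does not factor through a proper Levi subgroup.
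Let $G'$ be a quotient of $G$ with simple Lie algebra of rank at least two.
Then $\bfF$ is spherical on $\Rep(G'_q)$.

If $G=G'$, then $\varphi$ is the only invariant state on $A$, and its GNS space satisfies $\cH^{\lambda_i}=\C\Omega$ for all $i\in I$.
\end{thm}
\begin{proof}
Let $I'$ be the component belonging to $G'$, and let $\psi$ be an extreme invariant state.
By Proposition \ref{prop:gauss} and Corollary \ref{cor:detect}(2), the comodule $\iota(A)[\Omega]=(\id\otimes\psi)\delta(A)$ is $I'$-trivial.
So $(\id\otimes\psi)\delta$ kills the isotypic component of every non-trivial irreducible representation of $G'_q$.
The algebra of the restriction of $\bfF$ to $\Rep(G'_q)$ is the sum of these components and $\C$.
Lemma \ref{lem:traces} shows that this restriction is spherical.

If $G=G'$, we have shown that every extreme invariant state equals $\varphi$, and uniqueness follows from Krein--Milman.
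Moreover $\iota(A)^{\lambda_i}=\C(1\otimes\Omega)$ by Proposition \ref{prop:gauss}.
If $m\in\cH^{\lambda_i}$ is orthogonal to $\Omega$, then $\iota(A)[m]=0$ by Corollary \ref{cor:detect}(1).
Applying $\varepsilon$ shows that $m$ is orthogonal to $A\Omega$, so $m=0$.
\end{proof}

\subsection{Proper spherical quotients are finite}

In this subsection, $G$ is simple of rank at least two, and $\bfF:\cC\to\cD$ is dominant and spherical but not an equivalence.
So $A\ne\C$.
By Example \ref{ex:levi}, Theorem \ref{thm:NZ} applies.
Let $(\cH,\pi,\Omega)$ belong to $\varphi$.
Since $\varphi$ is faithful, we identify $A$ with $A\Omega$.

\begin{lem}\label{lem:faithful}
Let $U$ be irreducible, and let $\xi\in H_U$ be a unit vector of weight zero with $\pi(u_{\xi\xi})=1$.
Then $U$ is trivial.
\end{lem}
\begin{proof}
By unitarity, $\pi(u_{\zeta\xi})=\langle\xi,\zeta\rangle$ for all $\zeta$.
So $\pi$ factors through the quantum subgroup fixing $\xi$.
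This subgroup contains $T$, so it is some $L_{J,q}$ by Lemma \ref{lem:levi}.
Suppose $U$ is non-trivial.
Then there is an $i\notin J$, and the line $\C e_+\subset V_{\lambda_i}$ is $L_{J,q}$-invariant.
Hence $\pi(u_{a+})=\pi(u_{+a})=0$ for $a\ne+$, and $\pi(s)$ is a weight preserving unitary which maps $A$ onto $A$.

Rewrite \eqref{eq:YD} as $\delta(x_{(1)}\act a)(x_{(2)}\otimes1)=x_{(1)}a_{(1)}\otimes x_{(2)}\act a_{(2)}$.
For $x=s$ this becomes
$$\delta(s\act a)(s\otimes1)=sa_{(1)}\otimes s\act a_{(2)}.$$
Apply $E_i$ to the first leg, and put $\partial=(E_i\otimes\id)\delta$.
We get $\partial\,\pi(s)=q^{(\alpha_i,\lambda_i)}\pi(s)\,\partial$ on $A$.

It follows that $\pi(s)$ restricts to a unitary of $A_\mu\cap\ker\partial^n$, for each weight $\mu$ and each $n$.
Only finitely many $SU_{q_i}(2)$-types meet this space, so $\partial$ is bounded on it.
Comparing norms shows that $\partial$ vanishes on it.
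These spaces span $A$, so $E_i$ acts as zero in every representation occurring in $A$.
As $G$ is simple, this forces $A=\C$, a contradiction.
\end{proof}

Following \cite{NY17}, let $\widehat\cD(U,W)$ be the space of bounded families $t_Z\in\cD(Z\otimes U,Z\otimes W)$ which are natural in $Z\in\cD$.
These form a C*-tensor category containing $\cD$, with
$$(t\otimes\id_Y)_Z=t_Z\otimes\id_Y,\qquad(\id_Y\otimes t)_Z=t_{Z\otimes Y},\qquad\widehat\cD(1,1)=\ell^\infty(\Irr\cD).$$
Let $\widehat A\supseteq A$ be its commutative YD algebra, and choose an invariant state $\widehat\psi$ on $\widehat A$.

\begin{prop}\label{prop:factor}
We have $(\id\otimes\widehat\psi)\delta=\widehat\psi(\,\cdot\,)1$ on $\widehat A$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:NZ}, $\widehat\psi$ restricts to $\varphi$ on $A$.
So $\cH$ is a subspace of the GNS space of $\widehat\psi$.
The projection $e$ onto it preserves weights and commutes with the action of $\cO$.
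Hence $b\mapsto b_{(1)}\otimes e\,b_{(2)}\Omega$ is a YD map $\widehat A\to\cO\otimes\cH$.
Closing each isotypic component of its image gives a closed induced submodule $\cE$, and $\cE[\Omega]$ contains $(\id\otimes\widehat\psi)\delta(\widehat A)$.
By Corollary \ref{cor:detect}(2), it suffices to show that each $\cE^{\lambda_i}$ is a trivial comodule.
By Theorem \ref{thm:NZ}, $\cE^{\lambda_i}\subseteq\cO\otimes\Omega$.

For $a,a'\in A$ and $b\in\widehat A$, \eqref{eq:comm} and Lemma \ref{lem:states}(2) give
$$\widehat\psi(a'ab)=\widehat\psi\bigl(\theta(S^{-1}(b_{(1)})\act a)\,a'\,b_{(2)}\bigr).$$
Note that $\theta(A)\subseteq A$.
By continuity, every $\sum_kf_k\otimes m_k\in\cE$ therefore satisfies
$$\sum_k\varepsilon(f_k)\langle a'a\,m_k,\Omega\rangle=\sum_k\langle\theta(S^{-1}(f_k)\act a)\,a'\,m_k,\Omega\rangle.$$
For $f\otimes\Omega\in\cE$, this reads $\varepsilon(f)\varphi(a'a)=\varphi(a'(S^{-1}(f)\act a))$.
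That is, $\pi(S^{-1}(f))=\varepsilon(f)$.

Suppose an irreducible $U$ occurs in $\cE^{\lambda_i}$.
Then there is a unit vector $\xi\in H_U$, of weight zero, with $u_{\zeta\xi}\otimes\Omega\in\cE$ for all $\zeta$.
Since $S^{-1}(u_{\xi\xi})=u_{\xi\xi}^*$, we get $\pi(u_{\xi\xi})=1$.
By Lemma \ref{lem:faithful}, $U$ is trivial.
\end{proof}

\begin{thm}\label{thm:finite}
$\cD$ is a fusion category, and $q$ is an algebraic unit.
\end{thm}
\begin{proof}
Let $X\in\cC$ be a self-conjugate generating object containing $1$, and put $d=d(X)$.
For $j,k\in\Irr\cD$, let $N_{jk}=\dim\cD(k,j\otimes X)$.
This matrix is symmetric and irreducible.
Since $\bfF$ is spherical, $\sum_kN_{jk}d_k=d\,d_j$, and $\|N\|\le d$ on $\ell^2(\Irr\cD)$.

\medskip\noindent\textbf{Step 1: amenability.}
Suppose $\|N\|<\tau<d$.
Let $\gamma=\sum_{n\ge0}\tau^{-n}N^n\mathbf e$, where $\mathbf e$ is the basis vector of the unit object.
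Then $\gamma$ is strictly positive and $N\gamma\le\tau\gamma$.
Define $t\in\widehat\cD(X,X)$ by letting $t_j$ act on the $k$-isotypic part of $j\otimes X$ by the scalar $\gamma_kd_j/(\gamma_jd_k)$.
These scalars are at most $\tau d$, so $t$ is bounded.

The function $\Tr^r(t)$ is computed by decomposing $j\otimes X$, and $\Tr^\ell(t)$ by decomposing $k\otimes\overline X$.
This gives
\begin{align*}
\Tr^r(t)_j&=\sum_kN_{jk}\frac{d_k}{d_j}\cdot\frac{\gamma_kd_j}{\gamma_jd_k}\le\tau,\\
\Tr^\ell(t)_k&=\sum_jN_{jk}\frac{d_j}{d_k}\cdot\frac{\gamma_kd_j}{\gamma_jd_k}
\ge\frac{\bigl(\sum_jN_{jk}d_j/d_k\bigr)^2}{\sum_jN_{jk}\gamma_j/\gamma_k}\ge\frac{d^2}{\tau}>\tau,
\end{align*}
using Cauchy--Schwarz.
But $\widehat\psi(\Tr^rt)=\widehat\psi(\Tr^\ell t)$ by Proposition \ref{prop:factor} and Lemma \ref{lem:traces}.
This contradiction shows $\|N\|=d$.

\medskip\noindent\textbf{Step 2: property (T).}
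Recall from \cite{PV15} that a representation of a fusion algebra is \emph{admissible} if its vector functionals, divided by the dimension function, define cp-multipliers.
The regular representation of $\cD$ is admissible.
Composing a cp-multiplier on $\cD$ with the expectation $\id\otimes\varphi$ of Lemma \ref{lem:traces} gives a cp-multiplier on $\cC$, and the corresponding functional is the pullback along $\bfF$.
So the fusion algebra of $\cC$ acts admissibly on $\ell^2(\Irr\cD)$.
Up to the relabeling $j\mapsto\overline j$, the object $X$ acts by $N$.

Since $N$ has non-negative entries and norm $d$, and $X$ generates $\cC$, this representation has almost invariant vectors.
The category $\cC$ has property (T).
For simply connected $G$ this is Arano's theorem \cite{Ara17}, and it passes to the kernel of a grading by a finite group \cite[\S5]{PV15}.
So there is a non-zero $v\in\ell^2(\Irr\cD)$ with $Nv=dv$.
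The function $|v_j|/d_j$ attains its maximum, and it is subharmonic for the irreducible Markov kernel $N_{jk}d_k/(d\,d_j)$.
It is therefore a non-zero constant.
As $v\in\ell^2$ and $d_j\ge1$, the set $\Irr\cD$ is finite.

\medskip\noindent\textbf{Step 3: arithmetic.}
Dimensions in a fusion category are algebraic integers.
For a non-trivial irreducible $V$, the dimension $d(V)$ is a symmetric Laurent polynomial in $q$ of positive degree, with integer coefficients and leading coefficient $1$.
So $q$ and $q^{-1}$ are algebraic integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If (3) fails, then $\bfF$ is spherical by Theorem \ref{thm:NZ}, and (1) or (2) holds by Theorem \ref{thm:finite}, which also gives the condition on $q$.
Cases (1) and (2) exclude each other, since $\Irr\cC$ is infinite.
Both exclude (3) by Example \ref{ex:levi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
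Choose a minimal Levi subgroup $L$ through which the functor factors.
Then $\bfF'$ does not factor through a proper Levi subgroup of $L$.
By Theorem \ref{thm:NZ}, applied to $L$, it is spherical on $\Rep(G'_q)$.
Now apply Theorem \ref{thm:finite} to $G'$ and the subcategory of $\cD$ generated by the image of $\Rep(G'_q)$.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Theorem \ref{thm:C}]
(1) The even half of $\mathcal Q^V_\bullet$ is generated by $V\otimes\overline V$, so it is $\Rep(G'_q)$ for the adjoint form $G'$ of $G$.
An inclusion $\mathcal Q^V_\bullet\subseteq\mathcal P_\bullet$ induces a dominant unitary tensor functor between the even halves.
It is spherical, because cups and caps are balanced in $\mathcal P_\bullet$.
In both planar algebras, the $n$-box spaces have the dimension of the space of morphisms $1\to(V\otimes\overline V)^{\otimes n}$ in the even half.
So if the inclusion is proper, the functor is not an equivalence, and we are in case (2) of Theorem \ref{thm:A}.

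(2) The bimodules $\bfF(U)$ generate a rigid C*-tensor category.
The restriction of $V$ to a proper Levi subgroup $L$ is reducible, since the connected center of $L$ does not act by scalars.
This excludes case (3) of Theorem \ref{thm:A}, and the assumption on $q$ excludes case (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
(1) A fiber functor is not fully faithful on any $\Rep(G'_q)$ with $G'$ non-trivial.
So the Levi subgroup in Theorem \ref{thm:B} has no simple quotient of rank at least two.

(2) A unitary fiber functor is spherical exactly when its compact quantum group is of Kac type.
Otherwise, by Theorem \ref{thm:NZ}, it factors through a proper Levi subgroup of $SU_q(3)$.
Each of these lies in one of the two standard copies of $U_q(2)$.
\end{proof}

We end with a known example, not used above, which shows that case (2) of Theorem \ref{thm:A} cannot be removed.

\begin{ex}[The Higman--Sims graph]\label{ex:HS}
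Jaeger found a spin model for the Kauffman polynomial on the $100$ vertices of the Higman--Sims graph \cite{Jae92}.
Kuperberg showed that it satisfies the skein relations of quantum $Sp(4)$ with $q^2+q^{-2}=3$ \cite{Kup97}.
At this value, the four dimensional representation $V$ has quantum dimension $10$, and the summands of $V\otimes\overline V$ have quantum dimensions $1$, $22$ and $77$.
On even halves, the model gives a spherical functor from $\Rep(SO_q(5))$ to the representation category of the Higman--Sims group, which sends $V\otimes\overline V$ to the permutation representation on the vertices.
Here $q=(\sqrt5-1)/2$ is an algebraic unit, as Theorem \ref{thm:A} requires.
\end{ex}

\end{document}
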